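\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pH}{{}^{\mathrm{p}}\mathcal{H}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\et}{\text{\'et}}
\newcommand{\Lb}{\overline{L}}
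\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\title{Extending de~Rham--Witt forms over singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The extension theorems of Flenner, Greb--Kebekus--Kov\'acs--Peternell and Kebekus--Schnell fail for differential forms in characteristic $p$. We prove extension theorems of the same kind for de~Rham--Witt forms, in every dimension and for every $p$. A de~Rham--Witt form on the smooth locus of any normal variety has at most logarithmic poles along exceptional divisors. It has no poles if its degree is less than the codimension of the singular locus, or if the forms of some higher degree have none. In particular, all de~Rham--Witt forms extend over $F$-rational singularities. The results are integral and do not assume resolution of singularities.
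\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The Extension Problem}

Let $X$ be a normal variety of dimension $d$, with smooth locus $X_{\reg}$. The \emph{extension problem} asks when a differential form on $X_{\reg}$ stays regular on a resolution of $X$. Over the complex numbers, it has been answered in three stages. Van Straten--Steenbrink \cite{vSS} and Flenner \cite{Flenner} showed that $i$-forms extend if the singular locus has codimension greater than $i+1$. Greb--Kebekus--Kov\'acs--Peternell \cite{GKKP} showed that all forms extend over klt singularities, and that they extend with logarithmic poles over log canonical singularities. Kebekus--Schnell \cite{KS} then proved that if forms of some degree $j \leq d$ extend, so do forms of every smaller degree. In particular, all forms extend over rational singularities.

Let $k$ be a perfect field of characteristic $p>0$. Over $k$, each of these statements is false. For the logarithmic statement, see Graf \cite{Graf}. The others already fail in the following standard example, taken with $n=1$ and $d \geq 3$.

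\begin{example}\label{veronese}
Let $X$ be the affine cone over $(\PP^{d-1},\cO(p^n))$, where $d \geq 2$. This is an isolated toric singularity. The function $f=x_1^{p^n}$ has a divisor on $X_{\reg}$ which is divisible by $p^n$, so $\dlog[f]$ is a regular section of the truncated de~Rham--Witt sheaf $W_n\Omega^1$ on $X_{\reg}$. It has residue $1$ along the exceptional divisor of the blow-up of the vertex.
\end{example}

The known positive results in characteristic $p$ restrict the dimension or the degree, or impose a separate hypothesis for each degree. Graf \cite{Graf} treats log canonical surfaces for $p\geq 7$. Kawakami \cite{Kawakami} proves logarithmic extension when the Cartier operator on reflexive forms is surjective, and Kawakami--Sato \cite{KawakamiSato} prove it for $1$-forms on strongly $F$-regular singularities. See also \cite{Kawakami3,KW}.

In this paper, we study the problem for \emph{Witt forms}: that is, for sections of Illusie's sheaves $W\Omega^i=\varprojlim_n W_n\Omega^i$ \cite{Illusie}. Witt forms of top degree on singular varieties have been studied by Blickle--Esnault \cite{BE}, by Chatzistamatiou--R\"ulling \cite{CR}, and by Baudin \cite{Baudin}, who proved a Grauert--Riemenschneider theorem for them. Ertl--Miller \cite{EM} study all degrees using the $h$-topology. We know of no earlier extension theorem in the degrees $0<i<d$ beyond special cases such as finite quotient and toroidal singularities.

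A \emph{divisor over $X$} is a discrete valuation ring $O$ with fraction field $k(X)$ which is essentially of finite type over $k$ and dominates a local ring $\cO_{X,z}$. We call $z$ its \emph{center}. A Witt form on $k(X)$ is \emph{regular along $O$} if it lies in $W\Omega^*_O$. It is \emph{logarithmic along $O$} if it lies in $W\Omega^*_O+\dlog[t]\wedge W\Omega^*_O$, where $t$ is a uniformizer. Our first result needs no hypothesis on the singularities.

\begin{theorem}\label{thmA}
Let $X$ be a normal variety over $k$. Then every Witt form on $X_{\reg}$ is logarithmic along every divisor over $X$.
\end{theorem}

\begin{definition}
A normal variety $X$ has the \emph{extension property in degree $i$} if, for every open subset $X'\subseteq X$, every element of $W\Omega^i(X'_{\reg})$ is regular along every divisor over $X'$.
\end{definition}

If this property holds, then Witt $i$-forms on $X_{\reg}$ extend to every smooth variety with a birational morphism to $X$. Our main result is the following.

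\begin{theorem}\label{thmB}
Let $X$ be a normal variety of dimension $d$ over $k$.
\begin{enumerate}
\item If $X$ has the extension property in some degree $j\leq d$, then it has the extension property in every degree $i\leq j$.
\item If the singular locus of $X$ has codimension greater than $i$, then $X$ has the extension property in degree $i$.
\end{enumerate}
\end{theorem}

For example, Witt $1$-forms extend over every normal singularity. The range in $(2)$ is larger by one than Flenner's, and it is optimal (Example~\ref{sharp}).

\begin{corollary}\label{corC}
Let $X$ be a variety over $k$ with $F$-rational singularities, or more generally a normal variety which receives a finite surjection from such a variety. Then $X$ has the extension property in all degrees.
\end{corollary}

\begin{warning}
By Example~\ref{veronese}, one cannot replace $W\Omega^i$ by any truncation $W_n\Omega^i$ in Theorem~\ref{thmB} or Corollary~\ref{corC}. Note also that klt singularities in characteristic $p$ need not be $F$-rational. For these, Theorem~\ref{thmB} reduces the extension property to degree $d$, and we do not settle that case.
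\end{warning}

\subsection{Overview of the Proof}

Theorem~\ref{thmA} is elementary. At each finite level, Witt forms on $X_{\reg}$ have poles of bounded order. The operator $F$ preserves these forms and multiplies orders of poles by $p$, so the poles must be logarithmic. This is a version for Witt forms of Kawakami's argument with the Cartier operator \cite{Kawakami}. We carry it out in \S\ref{sec2}.

It remains to study the residues. For isolated complex singularities, van Straten--Steenbrink control these using the weights of the exceptional divisor, and Kebekus--Schnell treat the general case using the decomposition theorem for Hodge modules. We take from them the idea that the decomposition theorem governs residues. In \S\ref{sec4}, we use its $p$-adic version, due to Abe--Caro \cite{AC}, to prove a statement about the Frobenius slopes of an exceptional divisor over an algebraically closed field.

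The main difficulty is to apply this to non-isolated singularities. The residues then live on projective schemes $T$ over an \emph{imperfect} field $L$. The Witt forms on $T$ form a very large group, and those which involve differentials from $L$ vanish over the algebraic closure $\Lb$. In \S\ref{sec3}, we show that the slopes of $T_{\Lb}$ still control them. We first multiply a given form by as many differentials from $L$ as possible. The product is a trace from every purely inseparable extension of $L$, so it annihilates all cohomology classes which vanish over $\Lb$. On the other hand, it pairs nontrivially with a class built from $p$-adic \'etale cohomology. We combine these results in \S\ref{sec5}.

\subsection{Notation and Terminology}

Varieties are integral and separated. We write $\HH^j(S,W\Omega^i)$ for $\varprojlim_n\HH^j(S,W_n\Omega^i)$, and $W\Omega^i(S)$ when $j=0$. We write $\Fil^n$ for the kernel of $W\Omega^*\to W_n\Omega^*$, and abbreviate $\dlog[t]$ to $\dlog t$.

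If $T$ is smooth and projective over a perfect field, then $\HH^b(T)$ denotes its crystalline cohomology with $p$ inverted. By \cite[II.3]{Illusie}, the part of $\HH^{i+j}(T)$ with slopes in $[i,i+1)$ is $\HH^j(T,W\Omega^i)\otimes\Q$. We ignore signs which depend only on degrees and dimensions.

\subsection{Prerequisites}\label{prereq}

We use the following facts from \cite[I.1.14, I.2.19, I.3.4, I.3.5, I.3.9]{Illusie}. They hold on smooth $k$-schemes, and on their localizations and ind-\'etale extensions.
\begin{itemize}
\item[(W1)] The sheaf $W_n\Omega^i$ is a coherent $W_n\cO$-module, and its formation commutes with \'etale base change.
\item[(W2)] It has a finite filtration by submodules whose quotients are vector bundles, a function $a$ acting through $[a]^p$. In particular, a Witt form on the function field is regular if it is regular in codimension one.
\item[(W3)] The kernel of $p^s$ on $W_{n+s}\Omega^i$ is the kernel of the restriction to $W_n\Omega^i$. The operators $p$ and $F$ are injective on $W\Omega^i$, and the absolute Frobenius acts by $p^iF$.
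\end{itemize}
Consequently, pullback of Witt forms along a finite extension of function fields is injective. For separable extensions this follows from (W1), and for purely inseparable extensions from (W3). The other results we need are stated in \S\ref{push}, \S\ref{criterion} and \S\ref{weights}.

\section{Poles of Witt Forms}\label{sec2}

In this section, we expand Witt forms as series in fractional powers of local coordinates. We read off poles and residues from these series, and prove Theorem~\ref{thmA}.

\subsection{Expansions in Coordinates}

\begin{notation}
Let $R$ be a regular Noetherian domain over $k$. We call $t_1,\dots,t_d\in R$ \emph{coordinates} if $R$ is a filtered colimit of \'etale $k[t_1,\dots,t_d]$-algebras. In this case, $R$ lifts uniquely to a $p$-complete, $p$-torsion-free $W(k)[t_1,\dots,t_d]$-algebra $\widetilde R$. This ring has a Frobenius lift $\varphi$ with $\varphi(t_l)=t_l^p$. It is free over $\varphi^e(\widetilde R)$, with basis the monomials whose exponents are all less than $p^e$.

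Let $I=(\Z[1/p]\cap[0,1))^d$. For $a\in I$, let $u(a)$ be the least $u\geq 0$ with $p^ua\in\Z^d$. Let $\Lambda_a$ be the exterior algebra over $\Z_p$ on the $d$ generators
\[
\dlog t_l\quad(\text{for }a_l\neq 0),\qquad dt_l\quad(\text{for }a_l=0).
\]
Set $\overline a=\sum_l a_l\dlog t_l\in\Lambda_a[1/p]$ and $\Lambda(a)=\{\lambda\in\Lambda_a:\overline a\wedge\lambda\in\Lambda_a\}$.
\end{notation}

The next statement is a form of the description by ``integral forms'' due to Deligne and Illusie \cite[I.2]{Illusie}. We derive it from the saturation construction of Bhatt--Lurie--Mathew \cite{BLM}.

\begin{proposition}\label{expansion}
There is an isomorphism
\[
W\Omega^*_R\simeq\prod_{a\in I}t^a\,\widetilde R\otimes\Lambda(a),
\]
under which $\Fil^n$ is the product of the groups $p^{\max(0,n-u(a))}t^a\,\widetilde R\otimes\Lambda(a)$.
\end{proposition}

\begin{proof}
Let $\widehat\Omega$ be the completed de~Rham complex of $\widetilde R$. It has an injective $\varphi$-linear ring endomorphism $F$ with $F(dt_l)=t_l^p\dlog t_l$. Using the monomial bases above, we find
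\[
\widehat\Omega[F^{-1}]=\bigoplus_{a\in I}t^a\,\widetilde R\otimes\Lambda_a .
\]
After inverting $p$, the differential is $d(t^a\lambda)=t^a(d\lambda+\overline a\wedge\lambda)$. Let $M$ be the group of $x\in\widehat\Omega[F^{-1}]$ for which $dx$ is integral. Then $M=\bigoplus_a t^a\widetilde R\otimes\Lambda(a)$. By \cite[Remark~2.3.4, Corollary~4.2.3, Theorem~4.4.12]{BLM}, we have $W_n\Omega^*_R=M/(V^nM+dV^nM)$, where $V=pF^{-1}$.

The group $V^nM$ consists of the elements $p^nx$, where $x \in \widehat\Omega[F^{-1}]$ and $p^ndx$ is integral. It therefore decomposes according to $a$. For $a=0$, the component of $V^nM+dV^nM$ is $p^n\widehat\Omega$. For $a\neq0$, write $u=u(a)$ and $\kappa=p^u\overline a$. Then $\kappa$ is part of a basis of $\Lambda^1_a$, so $\Lambda(a)=p^u\Lambda_a+\kappa\Lambda_a$. With $v=\max(n,u)$, the component of $V^nM$ is $t^a\widetilde R\otimes(p^v\Lambda_a+p^n\kappa\Lambda_a)$. Adding its image under $d$ gives
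\[
t^a\widetilde R\otimes(p^v\Lambda_a+p^{v-u}\kappa\Lambda_a)=p^{v-u}t^a\widetilde R\otimes\Lambda(a).
\]
Only finitely many $a$ satisfy $u(a)<n$, so the result follows by passing to the limit.
\end{proof}

We write $\omega=\sum_at^a\omega_a$ for the expansion of a Witt form. By continuity, the following operations can be computed term by term: the operator $F$, multiplication by $[t_l]=t_l$, multiplication by $\dlog t_l$ when $t_l$ is a unit, and pullback along a map which lifts compatibly with $\varphi$.

\subsection{Logarithmic Poles and Residues}

Let $R$ have coordinates $t_1,\dots,t_d$ and fraction field $K$. Then $\widetilde R\subseteq\widetilde K$, and the quotient is $p$-torsion-free. Fix $m\leq d$, and let $\Lambda^{\log}_a$ be obtained from $\Lambda_a$ by replacing $dt_l$ with $\dlog t_l$ for $l\leq m$.

\begin{lemma}\label{logcrit}
A form $\omega\in W\Omega^*_K$ can be written as
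\begin{equation}\label{logform}
\omega=\sum_{J\subseteq\{1,\dots,m\}}\dlog t_J\wedge\alpha_J,\qquad\alpha_J\in W\Omega^*_R,
\end{equation}
if and only if $\omega_a\in\widetilde R\otimes\Lambda_a^{\log}$ for all $a$. Here $\dlog t_J=\bigwedge_{l\in J}\dlog t_l$.
\end{lemma}

\begin{proof}
Necessity is clear. For the converse, let $J(a)=\{l\leq m:a_l=0\}$. Write $\omega_a=\sum_{J\subseteq J(a)}\dlog t_J\wedge\alpha_{a,J}$, where $\alpha_{a,J}$ involves no generator with index in $J(a)$. Since $\overline a$ involves none of these generators either, each $\overline a\wedge\alpha_{a,J}$ is integral over $\widetilde K$, and therefore over $\widetilde R$. We can take $\alpha_J=\sum_at^a\alpha_{a,J}$.
\end{proof}

Let $O$ be a discrete valuation ring, essentially of finite type over $k$, with residue field $k_O$. It has coordinates in which $t_1$ is any given uniformizer and $t_2,\dots,t_d$ are units. For $\omega=\alpha+\dlog t_1\wedge\beta$ with $\alpha,\beta\in W\Omega^*_O$, we let $\Res(\omega)$ be the image of $\beta$ in $W\Omega^*_{k_O}$.

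\begin{lemma}\label{residue}
The residue of a logarithmic form $\omega$ is well defined, and it vanishes if and only if $\omega$ is regular. If $O'$ is a valuation ring above $O$ in a finite extension of its fraction field, then the pullback of $\omega$ is logarithmic along $O'$. It is regular along $O'$ if and only if $\omega$ is regular along $O$.
\end{lemma}

\begin{proof}
The map $W\Omega^*_O\to W\Omega^*_{k_O}$ kills $t_1$, $dt_1$, and all terms with $a_1\neq0$. So $\Res(\omega)$ is obtained by taking the terms $t^a\omega_a$ with $a_1=0$, extracting the coefficient of $\dlog t_1$, and reducing it modulo $t_1$. It follows that $\Res(\omega)$ does not depend on $\alpha$ and $\beta$, and that it vanishes exactly when $\omega$ is regular. Changing the uniformizer changes $\dlog t_1$ by a regular form, so it does not change the residue.

If $O'$ has ramification index $e$, then the pullback of $\omega$ is logarithmic, with residue $e$ times the pullback of $\Res(\omega)$. Both of these operations are injective (\S\ref{prereq}).
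\end{proof}

\begin{lemma}\label{snc}
Let $R$ be a regular local ring, essentially of finite type over $k$, with coordinates such that $t_1,\dots,t_m$ are part of a regular system of parameters. Suppose that $\omega$ is regular on $R'=R[(t_1\cdots t_m)^{-1}]$ and logarithmic along each $O_l=R_{(t_l)}$, $l\leq m$. Then $\omega$ has the form \eqref{logform}.
\end{lemma}

\begin{proof}
The coefficients of $\omega_a$ in the standard basis of $\Lambda^{\log}_a$ lie in $\widetilde{R'}$ and in each $\widetilde O_l$. The map $R'/R\to\bigoplus_lK/O_l$ is injective. By flatness, the same is true of its lift modulo each power of $p$. So the coefficients lie in $\widetilde R$, and Lemma~\ref{logcrit} applies.
\end{proof}

\subsection{The Proof of Theorem~\ref{thmA}}

We may assume that $X=\Spec(A)$ is affine, with function field $K$. Let $O\supseteq A$ be a divisor over $X$, with coordinates as above, and let $\omega\in W\Omega^i(X_{\reg})$. Let $\Lambda$ be the exterior algebra on all the $\dlog t_l$. By Lemma~\ref{logcrit}, we must show that $\omega_a\in\widetilde O\otimes\Lambda$ for each $a$. It is enough to prove this modulo $p^n$ for each $n$.

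Since $X$ is normal, the sections of any vector bundle on $X_{\reg}$ form a finite $A$-module. By (W2), the module $\HH^0(X_{\reg},W_n\Omega^i)$ is therefore finite over the Noetherian ring $W_n(A)$. By (W1), some power $[t_1]^N$ carries it into the image of $W_n\Omega^i_O$ in $W_n\Omega^i_K$. Apply this to $F^e\omega$ and take the term of index $0$. For every $e\geq 0$, we obtain
\[
t_1^N\sum_{u(b)\leq e}t^{p^eb}\,\varphi^e(\omega_b)\in(\widetilde O+p^n\widetilde K)\otimes\Lambda,
\]
where $\varphi$ acts trivially on $\Lambda$.

Given $a$, choose $e\geq u(a)$ with $N+p^ea_1<p^e$. The monomials with exponents less than $p^e$ form a basis both for $\widetilde O$ over $\varphi^e(\widetilde O)$ and for $\widetilde K$ over $\varphi^e(\widetilde K)$. The monomial $t_1^Nt^{p^ea}$ belongs to this basis, and its coefficient in the expression above is $\varphi^e(\omega_a)$. Hence $\omega_a\in(\widetilde O+p^n\widetilde K)\otimes\Lambda$. \qed

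\section{Witt Forms over an Imperfect Field}\label{sec3}

In this section, $L$ is either a finitely generated extension of $k$ of transcendence degree $r$, or the separable closure of such a field. We study the absolute Witt forms on a smooth projective $L$-scheme $T$. Our aim is a criterion, in terms of the slopes of $T_{\Lb}$, for a geometric operation to be injective on these forms (Proposition~\ref{inject}).

\subsection{Pushforward Maps}\label{push}

For a projective morphism $f\colon P\to Q$ of smooth $k$-schemes, of relative dimension $e$, Gros constructs maps
\[
f_*\colon\HH^j(P,W_n\Omega^i)\to\HH^{j-e}(Q,W_n\Omega^{i-e}).
\]
They have the following properties; see \cite[Ch.~II]{Gros} and \cite[\S\S1--3]{CR}.
\begin{itemize}
\item[(P1)] They are compatible with composition, restriction in $n$, the operator $F$, and flat base change among smooth schemes. They satisfy the projection formula. If $f$ is finite and flat, then $f_*1=\deg f$.
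\item[(P2)] Suppose that $f$ is the inclusion of a divisor with local equation $t$. Then $f_*$ is induced by the map to $\mathcal H^1_P(W_n\Omega^*_Q)$ which sends $\beta|_P$ to the class of $\dlog t\wedge\beta$.
\item[(P3)] The sheaf $W_n\Omega_P^{\dim P}$ is a dualizing sheaf for $(P,W_n\cO_P)$ \cite{Ekedahl}, and on forms of top degree $f_*$ is the trace map of Grothendieck duality.
\end{itemize}
By spreading out and passing to limits, we obtain the same maps for smooth projective schemes over $L$, and then over $\Lb$. Over $\Lb$ they agree, after inverting $p$, with the crystalline pushforward maps. Indeed, by Poincar\'e duality, both are determined by the projection formula and their effect on classes of points.

\begin{lemma}[Residue Theorem]\label{restheorem}
Let $P$ be a localization of a smooth $k$-scheme, and let $\iota_a\colon D_a\to P$ be finitely many distinct regular prime divisors. Suppose that a Witt form $\alpha$ is regular outside $D=\bigcup D_a$, and is logarithmic along each $D_a$ with residue $\eta_a\in W\Omega^*(D_a)$. Then $\sum_a\iota_{a*}\eta_a=0$ in $\HH^1(P,W\Omega^*)$.
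\end{lemma}

\begin{proof}
By (P2), the boundary of $\alpha$ in $\HH^1_D(P,W_n\Omega^*)$ agrees with $\sum\iota_{a*}\eta_a$ at the generic points of $D$. By (W2), there is no nonzero class of degree one supported in codimension two. The two classes are therefore equal, and a boundary maps to zero in $\HH^1(P,W_n\Omega^*)$.
\end{proof}

\begin{notation}
Let $g\colon T\to\Spec(L)$ be smooth and projective of pure dimension $n$. For $\eta\in W\Omega^{r+j}(T)$ and $y\in\HH^n(T,W\Omega^{n-j})$, we set
\[
\langle\eta,y\rangle=g_*(\eta\cup y)\in W\Omega^r_L .
\]
\end{notation}

\subsection{Full Forms}

\begin{definition}
A Witt form $\eta$ on a smooth $L$-scheme is \emph{$L$-full} if there is a $p$-basis $z_1,\dots,z_r$ of $L$ such that $\dlog z_l\wedge\eta=0$ for all $l$.
\end{definition}

Locally on a smooth $L$-scheme, we can extend $z=(z_1,\dots,z_r)$ to coordinates $(z,x)$. The condition then says that every term in the expansion of $\eta$ is divisible by $\dlog z_1\wedge\dots\wedge\dlog z_r$. In particular, a nonzero $L$-full form has degree $r+j$ for some $j\geq0$.

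\begin{proposition}\label{fullvanish}
Assume that $L$ is separably closed, and let $T$ be smooth and projective of pure dimension $n$ over $L$. Let $\eta\in W\Omega^{r+j}(T)$ be $L$-full. If the pullback of $y\in\HH^n(T,W\Omega^{n-j})$ to $T_{\Lb}$ is torsion, then $\langle\eta,y\rangle=0$.
\end{proposition}

\begin{proof}
Let $q$ be a power of $p$, and let $f\colon T_q\to T$ be the base change to $L^{1/q}$. It is finite and flat of degree $q^r$. We claim that $f^*\eta$ is divisible by $q^r$. Since $W\Omega^*$ is torsion-free, this is a local question.

Use coordinates $(z,x)$ on $T$ and $(w,x)$ on $T_q$, where $w_l^q=z_l$. Write $\dlog z$ and $\dlog w$ for the products of the $r$ corresponding forms, and split each index as $a=(a',a'')$. The term of $\eta$ with index $a$ can be written as $z^{a'}x^{a''}\dlog z\wedge\lambda$, where $\lambda$ involves only the differentials of $x$. Its integrality condition says only that $\overline{a''}\wedge\lambda$ is integral, since $\overline{a'}\wedge\dlog z=0$. Its pullback is $q^r$ times $w^{qa'}x^{a''}\dlog w\wedge\lambda$, and this last expression satisfies the integrality condition on $T_q$ for the same reason. Only finitely many $a$ contribute to each index on $T_q$. The claim now follows from Proposition~\ref{expansion}.

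Write $f^*\eta=q^r\eta_q$. Since $f_*f^*=q^r$, we have $f_*\eta_q=\eta$. As $W\Omega^r_L$ is torsion-free, we may assume that $y$ vanishes on $T_{\Lb}$. Fix a level $N$. Since $\Lb=\bigcup_qL^{1/q}$ and $W_N\Omega^*$ commutes with filtered colimits, $f^*y$ vanishes at level $N$ for some $q$. Then $\eta\cup y=f_*(\eta_q\cup f^*y)$ also vanishes at level $N$.
\end{proof}

\subsection{Detection by \'Etale Cohomology}

We next construct classes which pair nontrivially with a given full form. We begin with forms of top degree.

\begin{proposition}\label{detect}
Assume that $L$ is separably closed, and let $S$ be smooth and projective of pure dimension $j$ over $L$. For each nonzero $\eta\in W\Omega^{r+j}(S)$, there is a class $\beta$ in the image of $\HH^j_{\et}(S,\Z_p)\to\HH^j(S,W\cO)$ with $\langle\eta,\beta\rangle\neq0$.
\end{proposition}

\begin{proof}
Set $M_N=\HH^j(S,W_N\cO)$. It has commuting endomorphisms $F$ and $V$ with $FV=p$ and $V^N=0$. Since $\HH^j$ is right exact, $M_N/VM_N=M_1$. Let $M'_N\subseteq M_N$ be the $W_N(L)$-submodule generated by the image of $\HH^j_{\et}(S,\Z_p)$. It is stable under $F$. It is also stable under $V$, because $V(a\beta)=V(a)\beta$ when $F\beta=\beta$.

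We use two standard facts about a $p$-linear endomorphism $F$ of a finite-dimensional vector space over a separably closed field: the map $F-1$ is surjective, and the image of some power of $F$ lies in the span of the fixed vectors. By the first fact and the Artin--Schreier sequence, $\HH^{j+1}_{\et}(S,\F_p)=0$. So every fixed vector of $M_1$ comes from $\HH^j_{\et}(S,\Z_p)$. By the second, $F^eM_1\subseteq M_1'$ for some $e$.

It follows that $F^eM_N\subseteq M'_N+VM_N$ for all $N$, and therefore
\[
p^{es}M_N=V^{es}F^{es}M_N\subseteq M'_N+V^{es+s}M_N
\]
for all $s$. Take $N=es+s$, so that $p^{es}M_N\subseteq M'_N$. If $\eta$ pairs to zero with every $\beta$, then $p^{es}\eta$ pairs to zero with $M_N$. By (P3) and Grothendieck duality,
\[
\HH^0(S,W_N\Omega^{r+j})\simeq\Hom_{W_N(L)}(M_N,W_N\Omega^r_L).
\]
So $p^{es}\eta$ vanishes at level $N$. By (W3), $\eta$ vanishes at level $s$. Since $s$ is arbitrary, $\eta=0$.
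\end{proof}

To reach top degree, we cut by generic hyperplanes. By \emph{adjoining variables} to a pair $(L,\eta)$, we mean replacing $L$ by a purely transcendental extension $L(u_0,\dots,u_s)$ and $\eta$ by $\eta\wedge\dlog u_0\wedge\dots\wedge\dlog u_s$. This preserves fullness, and it preserves the integer $j=\deg(\eta)-r$.

\begin{lemma}\label{slice}
Assume that $L$ is finitely generated over $k$, and let $T$ be smooth and projective of pure dimension $n$ over $L$. Let $\eta\in W\Omega^{r+j}(T)$ be nonzero and $L$-full. After adjoining variables, there is a smooth closed subscheme $S\subseteq T$ of pure dimension $j$ with $\eta|_S\neq0$.
\end{lemma}

\begin{proof}
By induction on $n$, it suffices to find such a subscheme of dimension $n-1$ when $j<n$. Embed $T$ in $\PP^s$ with no component in a coordinate hyperplane, and let $x_1,\dots,x_s$ be the affine coordinates. Adjoin variables $u_0,\dots,u_s$, and let $S$ be the hyperplane section $u_0=\sum_{l\geq1}u_lx_l$. It is smooth by Bertini's theorem.

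Let $K$ be the function field of a component of $T$ on which $\eta\neq0$. A $p$-basis of $L$ together with some of the $x_l$ gives coordinates on $K$. Since $\eta$ does not have top degree, its expansion shows that it is not annihilated by the $\dlog$ of every coordinate. As $\eta$ is $L$-full, we may assume that $\eta\wedge\dlog x_1\neq0$. The corresponding component of $S$ has function field $K(u_1,\dots,u_s)$, on which our new form is
\[
\eta\wedge\dlog(u_1x_1+\dots+u_sx_s)\wedge\dlog u_1\wedge\dots\wedge\dlog u_s .
\]
Taking residues successively along $u_s=0,\dots,u_1=0$ gives $\pm\eta\wedge\dlog x_1$. So the form is nonzero.
\end{proof}

\subsection{An Injectivity Criterion}\label{criterion}

\begin{definition}
Let $T$ and $T'$ be smooth projective $L$-schemes of pure dimension. A \emph{geometric operator} $\gamma$ from the cohomology of $T$ to that of $T'$ is an integral linear combination of composites of pullbacks and pushforwards along morphisms of smooth projective $L$-schemes, all having the same cohomological degree. Its \emph{transpose} $\rho$ is obtained by reversing each composite and exchanging pullbacks with pushforwards.
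\end{definition}

By the projection formula, $\gamma(\eta)=0$ implies that $\langle\eta,\rho(y')\rangle=0$ for all $y'$.

\begin{proposition}\label{inject}
Assume that $L$ is finitely generated over $k$. Let $\gamma$ be a geometric operator from $T$ to $T'$ with transpose $\rho$, and let $n=\dim T$. Suppose that $\gamma(\eta)=0$ for some nonzero $L$-full form $\eta\in W\Omega^{r+j}(T)$. Then $n-j$ is a slope of the cokernel of $\rho$ in $\HH^{2n-j}(T_{\Lb})$.
\end{proposition}

For the proof, we need to lift classes through $\rho$ without passing to $\Lb$. We use the following results about a smooth projective morphism $f\colon\mathcal P\to B$, where $B$ is a smooth affine variety over a finite field or over $\overline{\F}_p$.
\begin{itemize}
\item[(I1)] There are convergent $F$-isocrystals $R^bf_*$ on $B$ whose fibers are the groups $\HH^b$ of the fibers of $f$ \cite{Ogus}. They are overconvergent \cite{Lazda}, and so is every morphism of $F$-isocrystals between their Tate twists \cite{Kedlaya}.
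\item[(I2)] Over a finite field, $R^bf_*$ is pure \cite{KM}. It is therefore semisimple as an overconvergent isocrystal, after forgetting Frobenius \cite[\S4.3]{AC}.
\item[(I3)] The Leray spectral sequence for the rational crystalline cohomology of $\mathcal P$ degenerates \cite[\S2]{Morrow}. By the hard Lefschetz theorem on the fibers \cite{KM}, a relatively ample class gives a canonical splitting of the Leray filtration \cite{Deligne}. This splitting does not change when the class is rescaled, so it commutes with Frobenius.
\end{itemize}

\begin{lemma}\label{quasiinverse}
Assume that $L$ is separably closed, and let $\rho\colon\HH^{b'}(T'_{\Lb})\to\HH^b(T_{\Lb})$ be induced by a geometric operator over $L$. Then, for a suitable $h$, there is a class $\Gamma\in\HH^h(T\times_LT',W\Omega^h)\otimes\Q$ whose action as a correspondence over $\Lb$ satisfies $\rho\Gamma\rho=\rho$ on $\HH^{b'}(T'_{\Lb})$.
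\end{lemma}

\begin{proof}
Spread out $T$, $T'$ and the morphisms defining $\rho$ over a smooth, affine, geometrically connected variety $B$ over a finite field. By (I1), $\rho$ comes from a morphism $\cM'\to\cM$ of overconvergent $F$-isocrystals, where $\cM'$ includes a Tate twist. Let $\Hom$ denote morphisms of the underlying isocrystals. The map
\[
\Hom(\cM,\cM')\to\Hom(\cM',\cM),\qquad\Gamma\mapsto\rho\Gamma\rho,
\]
is a morphism of finite-dimensional $F$-isocrystals over the finite field. By (I2), its image contains the Frobenius-fixed vector $\rho$. By the Dieudonn\'e--Manin theorem, $\rho$ has a Frobenius-fixed preimage after extending the constants to $\overline{\F}_p\subseteq L$.

Let $\mathcal P\to B_{\overline{\F}_p}$ be the model of $T\times_LT'$. By the K\"unneth formula and Poincar\'e duality, this preimage is a horizontal section of the relative cohomology in some degree $2h$, on which Frobenius acts by $p^h$. By (I3), it lifts to a class
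\[
\Gamma\in\HH^{2h}(\mathcal P,W\Omega^\bullet)\otimes\Q,\qquad\varphi(\Gamma)=p^h\Gamma,
\]
where $\HH^{2h}$ now denotes hypercohomology.

The quotient complex $W\Omega^{<h}$ has an endomorphism $\psi$, given in degree $i$ by $p^{h-1-i}V$. We have $\psi\varphi=p^h$. Moreover, $1-\psi$ is invertible, since $\psi$ is nilpotent at each finite level. The image of $\Gamma$ in the rational hypercohomology of $W\Omega^{<h}$ is fixed by $\psi$, so it vanishes. Thus $\Gamma$ lifts to $W\Omega^{\geq h}$, and determines a class in $\HH^h(\mathcal P,W\Omega^h)\otimes\Q$. Over $\Lb$, this class is the component of $\Gamma$ with slopes in $[h,h+1)$, which is $\Gamma$ itself. Its pullback to $T\times_LT'$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{inject}]
Adjoining variables and passing to the separable closure preserve the equation $\gamma(\eta)=0$, by (P1). They do not change the slopes in question. By Lemma~\ref{slice}, we may therefore assume that $L$ is separably closed, and that $\iota\colon S\to T$ is a smooth closed subscheme of dimension $j$ with $\iota^*\eta\neq0$. Choose $\beta$ as in Proposition~\ref{detect}, and set $y=\iota_*\beta\in\HH^n(T,W\Omega^{n-j})$. Then
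\[
\langle\eta,y\rangle=\langle\iota^*\eta,\beta\rangle\neq0 .
\]
Since $Fy=y$, the image of $y$ in $\HH^{2n-j}(T_{\Lb})$ has slope $n-j$.

Suppose that the cokernel of $\rho$ does not have this slope. Then the image of $y$ lies in the image of $\rho$. Choose $\Gamma$ as in Lemma~\ref{quasiinverse}. The class $\Gamma(y)$ is defined over $L$, and $y-\rho\Gamma(y)$ vanishes rationally over $\Lb$. After clearing denominators, Proposition~\ref{fullvanish} gives $\langle\eta,y\rangle=\langle\eta,\rho\Gamma(y)\rangle$. The right side vanishes because $\gamma(\eta)=0$. This is a contradiction.
\end{proof}

\section{The Slopes of an Exceptional Divisor}\label{sec4}

In this section, we show that the slopes appearing in Proposition~\ref{inject} do not occur for the operators attached to a contractible divisor, except in top degree.

\subsection{The Operators $\rho_m$}

Let $Y$ be a smooth, projective, geometrically connected variety of dimension $c$ over a field of characteristic $p$. Let $\pi\colon Y\to\PP^N$ be generically finite onto its image. Let $Z\subset\PP^N$ be a finite set of closed points, and suppose that $E=\pi^{-1}(Z)_{\mathrm{red}}$ is a strict normal crossings divisor with smooth strata.

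Order the components of $E$, and let $E^{(m)}$ be the disjoint union of their $m$-fold intersections. Write $\iota\colon E^{(1)}\to Y$ for the natural map. We set $\rho_1=\iota^*\iota_*$. For $m\geq2$, we let $\rho_m$ be the alternating sum of the restriction maps from $E^{(m-1)}$ to $E^{(m)}$.

\begin{proposition}\label{slopes}
Assume that the ground field is algebraically closed. Let $m\geq1$, $n=c-m$ and $0\leq j<n$. Then $n-j$ is not a slope of the cokernel of $\rho_m$ in $\HH^{2n-j}(E^{(m)})$.
\end{proposition}

For $c=2$, this says that the intersection matrix of $E$ is nondegenerate. For a resolution of an isolated complex singularity, its analogue follows from the Goresky--MacPherson purity theorem used in \cite{vSS}. Here $\pi$ may have other fibers of positive dimension, and we must show that they contribute only larger slopes.

\subsection{The Case of a Finite Field}\label{weights}

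For quasi-projective schemes over a finite field, Abe--Caro \cite[\S1.3, \S4]{AC} construct categories of $p$-adic coefficients with six operations, a perverse t-structure and a theory of weights. We use sheaf-theoretic notation, and write $\one$ for the constant object. On smooth varieties, the resulting cohomology is rigid cohomology. We need the following statements.
\begin{itemize}
\item[(D1)] The condition that a mixed complex has weights $\leq w$ is checked on stalks, and is preserved by $f_!$. It implies that $\pH^a$ has weights $\leq w+a$.
\item[(D2)] If $f$ is proper with smooth source, then $f_*\one$ is pure of weight $0$. After forgetting Frobenius, it is a direct sum of shifts of simple perverse objects.
\end{itemize}
We also use the fact that $\HH^b_c$ of a scheme of dimension at most $e$ has slopes $\geq b-e$. For smooth projective varieties, this follows from the description of slopes by Hodge--Witt cohomology. The general case follows by alterations and induction on $e$.

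\begin{lemma}\label{semipurity}
Assume that the ground field is finite. For $b\geq c$, the cokernel of $\HH^b_E(Y)\to\HH^b(E)$ has slopes $\geq b-c+2$.
\end{lemma}

\begin{proof}
Let $\cK=\pi_*\one$, regarded as a complex on $\pi(Y)$. After forgetting Frobenius, (D2) gives a decomposition $\cK=\cK_0\oplus\cK_1\oplus\cK_2$. Here the simple summands of $\cK_0$ have full support, those of $\cK_2$ are supported in $Z$, and $\cK_1$ contains the rest. Since $\pi$ is generically finite, $\cK_0[c]$ is perverse. It has no quotient supported at a point, so the stalks of $\cK_0$ lie in degrees less than $c$.

Choose a proper closed subset of $\pi(Y)$ containing $Z$ and the support of $\cK_1$, and let $A\subset Y$ be its inverse image. By \cite{deJong}, there is a surjection $u\colon D\to A$, where $D$ is smooth and projective, with components of dimension at most $c-1$. Write $\cK_A$ and $\cK_D$ for the pushforwards of the constant objects to $\pi(Y)$.

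By proper base change, $\cK_1\oplus\cK_2\to\cK_A$ is split injective. So the largest subobject of $\pH^a(\cK)$ with proper support injects into $\pH^a(\cK_A)$. This subobject is stable under Frobenius and pure of weight $a$. The stalks of the cone of $\one_A\to u_*\one_D$ compute the reduced cohomology of nonempty proper schemes, so this cone has weights $\leq0$. By (D1), the kernel of $\pH^a(\cK_A)\to\pH^a(\cK_D)$ has weights $\leq a-1$. It follows that $\pH^a(\cK_1)\to\pH^a(\cK_D)$ is injective.

Let $D'$ be the union of the components of $D$ which are not mapped into $Z$, and let $w\colon\cK\to\cK_{D'}$ be the pullback map. No simple summand of $\cK_1$ is supported in $Z$, so $w$ is still injective on each $\pH^a(\cK_1)$. By (D2) for $D'$, there is a map $\sigma\colon\cK_{D'}\to\cK_1$ such that $\sigma w|_{\cK_1}$ induces the identity on perverse cohomology. This composite is then an automorphism, so we can arrange that it is the identity.

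Now let $x\in\HH^b(E)=\HH^b(\cK|_Z)$. Since $b\geq c$, we can write $x=x_1+x_2$, with $x_l$ in the stalks of $\cK_l$. Suppose that $x$ vanishes on the fiber $D'_Z$ of $D'$ over $Z$. Then $x_1=-\sigma w(x_2)$, so $x$ is the image of $x_2$ under the morphism
\[
\mathrm{id}-\sigma w\colon\cK_2\to\cK .
\]
Since $\cK_2$ is supported in $Z$, the class $x$ comes from $\HH^b_E(Y)$.

We have shown that the image of $\HH^b_E(Y)$ contains the kernel of the Frobenius-equivariant map $\HH^b(E)\to\HH^b(D'_Z)$. The cokernel in the statement is therefore a subquotient of $\HH^b(D'_Z)$. As $\dim D'_Z\leq c-2$, its slopes are at least $b-c+2$.
\end{proof}

\subsection{The Proof of Proposition~\ref{slopes}}

Spread out the data over a smooth $\F_p$-variety. By (I1), the cokernel of $\rho_m$ comes from a convergent $F$-isocrystal. Its Newton polygon is constant on a dense open subset \cite{Katz}. We may therefore work over a finite field.

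Set $s=n-j$, $q=2n-j$ and $b=q+m-1$. Then $b\geq c$ and $s=b-c+1$. By Lemma~\ref{semipurity}, the slope $s$ part of $\HH^b(E)$ comes from $\HH^b_E(Y)$. In particular, it comes from $\HH^b(Y)$ and is pure of weight $b$.

The Mayer--Vietoris spectral sequence
\[
E_1^{a,q}=\HH^q(E^{(a+1)})\Longrightarrow\HH^{a+q}(E)
\]
degenerates at $E_2$ for weight reasons. The group $\HH^q(E^{(m+1)})$ has slopes at least $q-(n-1)=s+1$. So the slope $s$ part of $\HH^q(E^{(m)})$ consists of cocycles.

If $m\geq2$, the slope $s$ part of the cokernel of $\rho_m$ is thus the slope $s$ part of $E_2^{m-1,q}$. This is a subquotient of $\HH^b(E)$ of weight $q<b$, so it vanishes.

If $m=1$, the slope $s$ part of $\HH^b(E^{(1)})$ comes from that of $\HH^b(E)$, and so from $\HH^b_E(Y)$. It remains to see that the image of $\HH^b_E(Y)$ in $\HH^b(Y)$ is the image of $\iota_*$. By Poincar\'e duality, this says that a class in $\HH^{2c-b}(Y)$ which vanishes on $E^{(1)}$ also vanishes on $E$. This holds because the kernel of $\HH^{2c-b}(E)\to\HH^{2c-b}(E^{(1)})$ has weights less than $2c-b$. \qed

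\section{The Extension Theorem}\label{sec5}

We now prove Theorem~\ref{thmB} and draw some consequences.

\subsection{The Proof of Theorem~\ref{thmB}}

We will establish the following more precise statement.

\begin{theorem}\label{precise}
Let $X$ be a normal variety of dimension $d$ over $k$, and let $\omega\in W\Omega^i(X_{\reg})$. Suppose that $\omega$ is not regular along some divisor over $X$. Choose such a divisor whose center $z$ has the least possible codimension $c$. Then:
\begin{enumerate}
\item For each $i'$ with $i\leq i'\leq d$, there is a Witt $i'$-form on the smooth locus of a neighborhood of $z$ which is not regular along some divisor with center $z$.
\item We have $i\geq c$.
\end{enumerate}
\end{theorem}

The point $z$ must be singular, so the two assertions imply the two parts of Theorem~\ref{thmB}.

\begin{proof}
\emph{Step 1: An alteration.} Set $r=d-c$. Choose $r$ elements of $\cO_{X,z}$ whose residues are algebraically independent over $k$. They generate a subfield $L_0\subseteq\cO_{X,z}$, and $\cO_{X,z}$ is the local ring of a closed point, again denoted $z$, on a projective $L_0$-variety $X_0$ of dimension $c$. Choose a normal projective modification of $X_0$ on which the given divisor appears.

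Apply de~Jong's theorem \cite[Theorem~4.1]{deJong} to a component of this modification over $\overline{L_0}$, and descend to a finite extension $L$ of $L_0$. We obtain a smooth, projective, geometrically connected $L$-variety $Y$ and an alteration $\pi\colon Y\to X_0$. The set $E=\pi^{-1}(z)_{\mathrm{red}}$ is a strict normal crossings divisor with strata smooth over $L$, and one of its components lies above the given divisor.

Let $Y_z=Y\times_{X_0}\Spec(\cO_{X,z})$. Each prime divisor of $Y_z$ lies above a divisor over $X$. If it is not contained in $E$, then the center of that divisor has codimension less than $c$. By the minimality of $c$ and (W2), the form $\pi^*\omega$ is regular on $Y_z\setminus E$. By Theorem~\ref{thmA} and Lemma~\ref{residue}, it is logarithmic along each component of $E$, and at least one of its residues is nonzero.

\emph{Step 2: Iterated residues.} By Lemma~\ref{snc}, $\pi^*\omega$ has the shape \eqref{logform} at each point of $E$. So for each set $J$ of components, it has an iterated residue $\omega_J$ on their intersection $E_J$. The form $\omega_J$ is regular away from the other components. It is logarithmic along each $E_{J\cup\{a\}}$, with residue $\omega_{J\cup\{a\}}$ up to the usual alternating sign.

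Let $m\geq1$ be the largest size of a set $J$ with $\omega_J\neq0$. By Lemma~\ref{residue} and (W2), the forms $\omega_J$ with $|J|=m$ are regular. They define a nonzero element
\[
\eta\in W\Omega^{i-m}(E^{(m)}).
\]
Let $\gamma$ be the transpose of the operator $\rho_m$ of \S\ref{sec4}. We claim that $\gamma(\eta)=0$. For $m\geq2$, this is Lemma~\ref{restheorem}, applied to the forms $\omega_J$ with $|J|=m-1$. For $m=1$, the same lemma shows that $\iota_*\eta$ vanishes on $Y_z$. Since $E\subseteq Y_z$, we get $\iota^*\iota_*\eta=0$.

\emph{Step 3: A full form.} Consider products $\theta=\theta_0\,d\theta_1\wedge\dots\wedge d\theta_s$, where the $\theta_l$ are Witt vectors over a finitely generated $k$-subalgebra of $L_0$. They vanish if $s>r$. Choose one for which $\eta'=\theta\wedge\eta$ is nonzero, with $s$ as large as possible. By the projection formula, $\gamma(\eta')=0$.

We claim that $\eta'$ is $L$-full. By the maximality of $s$, it is annihilated at each level $N$ by $W_N\Omega^1_{L_0}$. By (W1), it is then annihilated by $\dlog w$ for every $w\in L^\times$ which is separable over $L_0$. For arbitrary $w\in L^\times$, some $w^{p^e}$ is separable over $L_0$. So $p^e\dlog w\wedge\eta'=0$, and $\dlog w\wedge\eta'=0$ by (W3).

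\emph{Step 4: Conclusion.} Let $n=c-m$ be the dimension of $E^{(m)}$ over $L$. Write the degree of $\eta'$ as $r+j$, where $0\leq j\leq n$. By Proposition~\ref{inject}, $n-j$ is a slope of the cokernel of $\rho_m$ in $\HH^{2n-j}(E^{(m)}_{\Lb})$. Proposition~\ref{slopes} then forces $j=n$. In other words,
\[
s+i-m=r+c-m,\qquad\text{so that}\qquad i+s=d .
\]
Since $s\leq r=d-c$, this proves $(2)$.

The Witt vectors $\theta_l$ are regular on an open neighborhood of $z$ in $X$. For $0\leq l\leq s$, the form $\theta_0\,d\theta_1\wedge\dots\wedge d\theta_l\wedge\omega$ has degree $i+l$ and is regular on the smooth locus of this neighborhood. Its pullback to $Y$ has a nonzero iterated residue, because $\eta'\neq0$. So it is not regular along the divisor over $X$ which lies below some component of $E$. This proves $(1)$.
\end{proof}

\begin{example}\label{sharp}
Let $A$ be an ordinary abelian variety of dimension $c-1\geq1$, and let $X$ be the normal cone over $A$ for an ample line bundle. There is a nonzero form $\beta\in W\Omega^{c-1}(A)$. If $t$ is a local fiber coordinate on the $\mathbf G_m$-bundle $X_{\reg}\to A$, then $\dlog t\wedge\beta$ does not depend on $t$, because $W\Omega^c_A=0$. This gives a Witt $c$-form on $X_{\reg}$ with residue $\beta$ along the exceptional divisor. So the bound in Theorem~\ref{thmB}(2) cannot be improved.
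\end{example}

\subsection{$F$-Rational Singularities}

Let $A$ be a domain of finite type over $k$, with canonical module $\omega_A$ and Cartier operator $C$. Recall that $A$ is $F$-rational if and only if it is Cohen--Macaulay and, for each nonzero $f\in A$, we have $C^e(f\omega_A)=\omega_A$ for some $e$ \cite{Smith}. Such a ring is normal. The following argument in top degree is the usual one for $F$-rational rings, carried out at each Witt level; compare \cite{BE,Baudin}.

\begin{lemma}\label{Frat}
An $F$-rational variety $X$ of dimension $d$ has the extension property in degree $d$.
\end{lemma}

\begin{proof}
We may assume that $X=\Spec(A)$. Set $M_n=\HH^0(X_{\reg},W_n\Omega^d)$. This is the canonical module of $W_n(A)$. Since $A$ is Cohen--Macaulay, duality gives exact sequences
\[
0\to M_{n-1}\xrightarrow{\ \underline p\ }M_n\xrightarrow{F^{n-1}}M_1\to0,
\]
where $\underline p$ means lifting and multiplying by $p$ \cite[\S4.1]{CR}. On $W\Omega^d$ the operator $F$ is bijective. Its inverse induces operators $C$ on the sheaves $W_n\Omega^d$. They commute with $\underline p$ and $F^{n-1}$, and for $n=1$ we recover the Cartier operator.

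Fix a divisor $O$ over $X$, and let $M'_n\subseteq M_n$ consist of the forms which are regular along $O$. It is stable under $C$. Since $M_n$ is finitely generated, it contains $[f]M_n$ for some nonzero $f\in A$. Hence $F^{n-1}(M'_n)$ contains $C^e(f^{p^{n-1}}M_1)$ for all $e$, and is equal to $M_1$. By induction on $n$, the module $M'_n$ also contains $\underline p\,M_{n-1}$. So $M'_n=M_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
For an $F$-rational variety, combine Lemma~\ref{Frat} with Theorem~\ref{thmB}. Now let $X'\to X$ be a finite surjection, with $X'$ $F$-rational and $X$ normal. The pullback of a Witt form on $X_{\reg}$ is regular in codimension one on $X'$. It is therefore regular on $X'_{\reg}$, and so along every divisor over $X'$. By Theorem~\ref{thmA} and Lemma~\ref{residue}, the original form is regular along every divisor over $X$. The same argument applies to each open subset of $X$.
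\end{proof}

We end with a global consequence and a consequence for ordinary differential forms.

\begin{corollary}
Let $X$ be a proper unirational variety with $F$-rational singularities over an algebraically closed field. Then $W\Omega^i(X_{\reg})=0$ for all $i>0$.
\end{corollary}

\begin{proof}
Choose a dominant, generically finite map $\PP^d\dashrightarrow X$, which may be inseparable. Pullback of Witt forms is injective. By Corollary~\ref{corC} and (W2), it takes values in $W\Omega^i(\PP^d)=0$.
\end{proof}

\begin{corollary}
Let $X$ be a normal variety over $k$ which is $F$-rational, or whose singular locus has codimension greater than $i$. Suppose that $X_{\reg}$ lifts, together with its Frobenius, to a smooth formal scheme $\mathfrak U$ over $W(k)$. Then the reduction modulo $p$ of every $i$-form on $\mathfrak U$ is regular along every divisor over $X$.
\end{corollary}

\begin{proof}
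The Frobenius lift gives a map $\Omega^i_{\mathfrak U}\to W\Omega^i_{X_{\reg}}$ whose composite with the projection to $\Omega^i_{X_{\reg}}$ is reduction modulo $p$ \cite[Corollary~4.2.3]{BLM}. Now apply Corollary~\ref{corC} or Theorem~\ref{thmB}.
\end{proof}

\end{document}
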